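# Folkman numbers are exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $t$ there is a $K_{t+1}$-free graph on at most $2^{Ct}$ vertices in which every two-colouring of the edges contains a monochromatic $K_t$. Here $C$ is an absolute constant. This proves a conjecture of Conlon, Fox and Sudakov. The best previous bound was $2^{O(t^3)}$.

## 1. Introduction

The *Folkman number* $f(t)$ is the least order of a $K_{t+1}$-free graph in which every red/blue edge-colouring contains a monochromatic $K_t$. Folkman [6] proved that it is finite, and Nešetřil and Rödl [10] extended this to more colours. Their bounds are of tower type. Doubly exponential bounds were found by Conlon and Gowers and by Rödl, Ruciński and Schacht (see [11]). The latter authors then proved $f(t)\le 2^{O(t^4\log t)}$ [11]. The best bound known before this paper is
$$f(t)\le 2^{O(t^3)},$$
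due to Balogh and Samotij [1].

From below, $f(t)$ is at least the Ramsey number of $K_t$, so $f(t)\ge 2^{t/2}$ for $t\ge2$. Conlon, Fox and Sudakov [4, Conjecture 3.9] conjectured that $f(t)$ is at most exponential. The same question is raised in [11], where an exponential bound is proved if one forbids only cliques of order $(4+\varepsilon)t$. We prove the conjecture.

**Theorem 1.** There is an absolute constant $C$ such that $f(t)\le 2^{Ct}$ for all $t$. Hence $f(t)=2^{\Theta(t)}$.

We treat two colours and make no attempt to optimise $C$.

**Method.** As in the construction of Conlon and Ferber [3], linear algebra over a finite field confines the possible cliques, while random colouring and random sampling supply the Ramsey property. They use this combination to destroy monochromatic cliques, and we use it to force them.

Suppose that $W$ has clique number $s$ and that all its large subsets contain a blue $K_s$. Join two copies of $W$ completely. Then either there is a blue $K_{2s}$, or red is dense between all large subsets of the two copies. This density passes to randomly sampled independent sets. We overlap many such joins so that the samples form complete multipartite graphs, and algebra ensures that no $K_{2s+1}$ appears. A large red clique is then assembled from boundedly many smaller ones, which come from cheaper off-diagonal instances of the problem.

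Several tools have known origins. Randomly coloured generalised quadrangles were used by Dudek and Rödl [5]. Lemma 5 is a variant of greedy embedding [9], Lemma 6 is dependent random choice [7], and Lemma 7 is an inheritance statement in the spirit of [8]. The gluing in Section 5 borrows the linear schemes of Shamir [12] and Blom [2]. We prove all the versions that we use.

## 2. Gadgets and blocks

The *density* of a set $U$ in a set $X$ is $|U\cap X|/|X|$. The blow-up $G(n)$ replaces each vertex of $G$ by $n$ independent copies. The blow-up of a vertex set $S$ is $S(n)$.

For real $d>0$, an *$(a,d)$-tree* is a nonempty set of ordered $a$-tuples of vertices with the following property: each prefix of length $j<a$ of a member extends in at least $d$ ways to a prefix of length $j+1$ of a member. The tree is *red* (or *blue*) if all its members are red (or blue) copies of $K_a$.

**Definition.** Let $1\le x\le y$. A *$\mu$-robust $(x,y)$-gadget of complexity at most $N$* is a graph $G$ with a family of vertex sets, called *labels*, such that:

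* **(G1)** $G$ has clique number at most $y$, and each label induces a graph of clique number at most $x$.
* **(G2)** There are at most $N$ vertices and at most $N$ labels.
* **(G3)** For every $n\ge1$, every red/blue colouring of $G(n)$ and every set $U$ of density at least $\mu$ in $G(n)$, there is a blue $(y,n/N)$-tree in $U$, or a red $(x,n/N)$-tree in $U\cap S(n)$ for some label $S$.

A *gadget* is a $1$-robust gadget. Taking $n=1$, a $(t,t)$-gadget of complexity at most $N$ shows that $f(t)\le N$.

**Lemma 2.** Let $0<\eta\le1/10$, and take a set of at most $1/\eta$ *roles*. There are a set $P$ of at most $\eta^{-17}$ points, a family of at most $\eta^{-17}$ subsets of $P$ called *blocks*, and, in each block, an assignment of roles to its points, such that:

(a) Two points lie in at most one block. If every two points of a set lie in a common block, then the whole set lies in a block.

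(b) For every $B\subseteq P$ of density at least $\eta$, some block contains points of $B$ in every role.

*Proof.* Take a prime $r\in[\eta^{-5},2\eta^{-5}]$ and a nondegenerate alternating form on $\mathbb F_r^4$. The points are the one-dimensional subspaces, and the blocks are the totally isotropic two-dimensional subspaces. Pairwise orthogonal points span a totally isotropic subspace, which has dimension at most $2$. This gives (a).

Each block has $r+1$ points and each point is in $r+1$ blocks. There are $(r+1)(r^2+1)\le\eta^{-17}$ points and equally many blocks.

Assign all roles independently and uniformly. Given $B$, at least $\eta|P|/2$ blocks contain at least $\eta r/2$ points of $B$. In each such block, $B$ misses some role with probability at most $\eta^{-1}e^{-\eta^2r/2}\le e^{-1/\eta^2}$. So (b) fails for $B$ with probability at most $e^{-|P|/(2\eta)}<2^{-|P|}$. Take a union bound over $B$. ∎

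**Lemma 3.** If there is an $(x,y)$-gadget $G$ of complexity at most $N$, and $0<\mu\le1/10$, then there is a $\mu$-robust one of complexity at most $(N/\mu)^{25}$.

*Proof.* Apply Lemma 2 with $\eta=\mu/(2N)$ and with $V(G)$ as the roles. Join two points of a block when their roles are adjacent in $G$. For each block and each label $S$ of $G$, the points of the block with roles in $S$ form a new label. Lemma 2(a) gives (G1).

If $U$ has density at least $\mu$ in the blow-up, then the points with at least $\mu n/2$ copies in $U$ have density at least $\mu/2$. By Lemma 2(b), $U$ contains a copy of $G(\lceil\mu n/2\rceil)$ over one block, to which (G3) applies. The new complexity is at most $\eta^{-18}\le(N/\mu)^{25}$. ∎

## 3. Lemmas on colourings

Fix a red/blue coloured graph and a vertex set $U$. Call a pair $(X,Y)$ of disjoint, completely joined sets *$(\nu,\delta)$-red* if the following holds: whenever $B\subseteq U\cap X$ and $B'\subseteq U\cap Y$ satisfy $|B|\ge\nu|X|$ and $|B'|\ge\nu|Y|$, the red density between $B$ and $B'$ is at least $\delta$.

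**Lemma 4.** If $X$ and $Y$ are partitioned so that each part of $X$ forms a $(\nu,\delta)$-red pair with each part of $Y$, then $(X,Y)$ is $(2\nu,\delta/4)$-red.

*Proof.* Given $B$ and $B'$, discard from each the parts in which its density is below $\nu$. At least half of each set remains, and the red density between the remainders is at least $\delta$. ∎

**Lemma 5.** Let $0<\delta\le1$ and let $V_1,\dots,V_b$ be pairwise $(\nu,\delta)$-red. Suppose that $U\cap V_i$ contains a red $(x_i,\gamma|V_i|)$-tree, where $x_i\ge1$ and $\sum x_i=x$. If $\nu\le\gamma(\delta/4)^{2x}$, then $U\cap\bigcup V_i$ contains a red $(x,\gamma(\delta/4)^x\min|V_i|)$-tree.

*Proof.* Let $T$ be an $(a,d)$-tree in $U\cap V_j$ with $d\ge\nu|V_j|$, and let $i\ne j$. Call $u\in U\cap V_i$ *bad for $T$* if its red neighbourhood contains no $(a,\delta d/2)$-subtree of $T$. Let $\beta_a$ be the largest possible density in $V_i$ of the bad vertices, so $\beta_0=0$.

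Let $D$ be the set of first entries of $T$, and let $T_v$ be the $(a-1,d)$-tree following $v\in D$. Fewer than $\nu|V_i|$ vertices of $U\cap V_i$ have fewer than $\delta|D|$ red neighbours in $D$. By Markov's inequality, at most $(2/\delta)\beta_{a-1}|V_i|$ vertices are bad for more than $\delta|D|/2$ of the trees $T_v$. No other vertex is bad for $T$. Thus $\beta_a\le\nu+(2/\delta)\beta_{a-1}$, and so $\beta_a\le\nu(2/\delta)^a$.

Now choose $x_1$ vertices along the first tree, then $x_2$ along the second, and so on. At each step, avoid the vertices that are bad for the current tree of some later part. Then pass to subtrees of the later trees inside the red neighbourhood of the chosen vertex.

The current tree in $V_i$ always offers at least $\gamma(\delta/2)^x|V_i|$ choices. We avoid at most $x\nu(2/\delta)^x|V_i|$ of them, which is at most half. The possible outcomes form the required tree. ∎

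**Lemma 6.** Let $A,s\ge1$ be integers. Suppose that $\mu\le1/4$, $\delta\le1/2$, $N\le\mu^{-A}$ and $4^{-5As\delta}\ge\mu$. Let $X,Y$ be disjoint and completely joined, with $|X|\le Nn$ and red density below $\delta$. Suppose that every subset of density at least $\mu/2$ in $X$, or in $Y$, contains a blue $(s,n/N)$-tree. Then $X\cup Y$ contains a blue $(2s,n/(2N))$-tree.

*Proof.* Choose $h=5As$ independent uniform vertices of $Y$, and let $X'$ be their common blue neighbourhood in $X$. By convexity,
$$\mathbb E|X'|\ge(1-\delta)^h|X|\ge4^{-\delta h}|X|\ge\mu|X|.$$
So $|X'|\ge\mu|X|/2$ with probability at least $\mu/2$.

Call an $s$-tuple in $X$ *bad* if it has fewer than $\mu|Y|$ common blue neighbours in $Y$. The expected number of bad tuples in $X'$ is at most $(Nn)^s\mu^h$. Hence there is an outcome with $|X'|\ge\mu|X|/2$ and with fewer than
$$4(Nn)^s\mu^{h-1}\le (n/(2N))^s$$
bad tuples in $X'$. Here we used $2N^2\le\mu^{-2A-1}$ and $h-2\ge(2A+1)s$.

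Take a blue $(s,n/N)$-tree in $X'$. By induction on $s$, whenever an $(s,d)$-tree is split into two classes, one class contains an $(s,d/2)$-tree. Such a subtree has at least $(d/2)^s$ members. Our tree therefore has an $(s,n/(2N))$-subtree without bad tuples. Follow each of its members by a blue $(s,n/N)$-tree in that member's common blue neighbourhood in $Y$. ∎

The next lemma is the random sampling step. It is essential that the sample does not depend on $\Phi$.

**Lemma 7.** Let $0<\nu\le1/10$ and $\varepsilon=\nu^4$. Let $q\ge1$ be an integer and $F$ a finite set with $|F|\ge q\varepsilon^{-10}$. There is a map $\tau:F\times F\to\mathbb Z_q$ with the following properties. For any finite set of the form $X=F\times\mathbb Z_q\times\Phi$ and any $\sigma\in F$, write
$$X_\sigma=\{(a,\tau(a,\sigma),\phi):a\in F,\ \phi\in\Phi\}.$$

(a) For uniform $\sigma$, the expected density of any set in $X_\sigma$ is at least its density in $X$ minus $2\varepsilon$.

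(b) Let $X,X'$ be two such sets forming an $(\varepsilon,\delta)$-red pair, with $\delta\ge4\varepsilon$. For independent uniform $\sigma,\sigma'$, the pair $(X_\sigma,X'_{\sigma'})$ is $(\nu,\delta/16)$-red with probability at least $1-20\nu$.

*Proof.* Put $h=\lceil16\varepsilon^{-5}\rceil$, so $h+2\le\varepsilon^{-6}$. A *system* is a list $R_0,R_1,\dots,R_h$ of subsets of $X$. Its *tests* are the sets
$$\{u\in R_0: u\in R_i\text{ for at most }j\text{ indices }i\in I\},\qquad I\subseteq[h],\quad 0\le j\le h.$$

First let $|\Phi|=1$, and choose $\tau$ uniformly at random. Fix a system. Call $\sigma$ *exceptional* if the densities of some test in $X_\sigma$ and in $X$ differ by more than $\varepsilon$. By Hoeffding's inequality, this has probability at most
$$2(h+1)2^he^{-2\varepsilon^2|F|}\le e^{-\varepsilon^2|F|},$$
independently for different $\sigma$. There are $2^{(h+1)q|F|}$ systems. So the probability that some system has more than $\varepsilon|F|$ exceptional values is at most $2^{(h+2)q|F|}e^{-\varepsilon^3|F|^2}<1$. Fix $\tau$ for which this does not happen. Then, for any tests $T_\sigma$ from a single system,
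$$\mathbb E_\sigma\left|\frac{|T_\sigma\cap X_\sigma|}{|X_\sigma|}-\frac{|T_\sigma|}{|X|}\right|\le2\varepsilon. \tag{1}$$
Averaging over $\phi\in\Phi$ extends (1) to every $\Phi$. Since $R_0$ is a test, (a) follows.

For (b) we prove a one-sided statement.

*If $(X,Y)$ is $(\alpha,\delta')$-red, with $\alpha,\delta'\ge\varepsilon$, and $\beta\ge\alpha$, then $(X_\sigma,Y)$ is $(\beta,\delta'/4)$-red with probability at least $1-10\alpha/\beta$.*

Let $\pi$ be the failure probability. For each failing $\sigma$, Markov's inequality gives a set $B_\sigma\subseteq U\cap Y$ with $|B_\sigma|\ge\beta|Y|$ such that at least $\beta|X_\sigma|/2$ vertices of $U\cap X_\sigma$ have fewer than $\delta'|B_\sigma|/2$ red neighbours in $B_\sigma$. On the other hand, all but at most $\alpha|X|$ vertices of $U\cap X$ have at least $\delta'|B_\sigma|$ red neighbours there.

Choose $y_1,\dots,y_h\in Y$ independently and uniformly. Let $R_0=U\cap X$, and let $R_i$ be the red neighbourhood of $y_i$ in $X$. Let $T_\sigma$ be the test with $I=\{i:y_i\in B_\sigma\}$ and $j=\lfloor 3\delta'h|B_\sigma|/(4|Y|)\rfloor$.

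By Chebyshev's inequality, a vertex of the first kind is outside $T_\sigma$ with probability at most $16/(h\varepsilon^4)\le\varepsilon$. Likewise, a vertex of the second kind is inside $T_\sigma$ with probability at most $\varepsilon$. Taking expectations in (1) gives
$$\pi(1-\varepsilon)\beta/2\le\alpha+3\varepsilon\le4\alpha,$$
so $\pi\le10\alpha/\beta$.

Apply this statement first to $X$ with $(\alpha,\beta)=(\nu^4,\nu^2)$, and then to $X'$ with $(\alpha,\beta)=(\nu^2,\nu)$. This proves (b). ∎

## 4. The induction

For $y\ge2$, put $y^-=y/2$ if $y$ is even and $y^-=y-1$ if $y$ is odd. Write $x\preceq y$ if $x$ occurs in the sequence $y,y^-,(y^-)^-,\dots,1$. Note that $\lfloor x/2\rfloor\preceq x$ for $x\ge2$.

**Proposition 8.** There is an absolute constant $c_0$ with the following property. Let $2\le x\preceq y$ and $s=y^-$. Let $k,A\ge1$ be integers, and suppose that
$$\delta=\frac{x}{10Ay},\qquad 0<\mu\le\min\{2^{-10k},(\delta/1024)^{2x}\}. \tag{2}$$
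Assume the following.

* **(H1)** $W$ is a $\mu^{3000}$-robust $(\min(x,s),s)$-gadget with chromatic number $q$ and complexity at most $N$, where $N\le\mu^{-A}$.
* **(H2)** There is an $(x',y)$-gadget of complexity at most $1/\mu$, and each of $\lfloor x/2\rfloor$ and $\lceil x/2\rceil$ is a sum of at most $2^{k-1}$ terms from $\{1,x'\}$.

Then there is a $\mu$-robust $(x,y)$-gadget with chromatic number at most $q\mu^{-c_0}$ and complexity at most $N(q/\mu)^{c_0k^2}$.

What matters is that $q$ has exponent one in the first bound and $N$ has exponent one in the second.

*Proof of Theorem 1 from Proposition 8.* Fix a large integer $m$. Put $k=2m^2+1$ and $A=2^{m^2}$, and take $C$ large in terms of $m$. We prove by induction on $x+y$ that for all $x\preceq y$ there is an $(x,y)$-gadget of complexity at most $2^{C\sqrt{xy}}$. The case $x=y=t$ gives the theorem.

For $x=1$, a single vertex forming a label has complexity $1$. Let $x\ge2$, and put $L=C\sqrt{xy}$ and $\ell=2^{-m}L$. Define
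$$y_0=y,\qquad y_{j+1}=y_j^-,\qquad x_j=\min(x,y_j),\qquad \mu_j=2^{-3000^jL/A}.$$
Stop at the first index $r$ with $r=4m$ or $y_r=1$. We have $x_j\preceq y_j$. For large $m$ we also have $\mu_j\ge2^{-\ell}$ for all $j\le r$.

Either $y_r=1$ or $y_r\le y/4^m$. So by induction there is an $(x_r,y_r)$-gadget of complexity at most $2^\ell$. Lemma 3 gives a $\mu_r$-robust one whose complexity, and hence chromatic number, is at most $2^{50\ell}$.

We now apply Proposition 8 to $(x_j,y_j,\mu_j)$ for $j=r-1,\dots,0$. Condition (2) holds for large $C$, because
$$2x_j\log_2(10240Ay_j/x_j)=O_m(\sqrt{x_jy_j}).$$

For (H2), take $x'=\max(1,\lfloor x_j/2^{k-1}\rfloor)$. Then $x'\preceq y_j$ and $x'<x_j$. Either $x'=1$ or $x'\le x_j/A^2$, so induction gives an $(x',y_j)$-gadget of complexity at most $2^{L/A}\le1/\mu_j$. Dividing $x_j$ by $2^{k-1}$ with remainder shows that each of $\lfloor x_j/2\rfloor$ and $\lceil x_j/2\rceil$ is a sum of at most $2^{k-2}$ terms $x'$ and at most $2^{k-2}$ terms $1$.

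Throughout these at most $4m$ applications, the binary logarithm of the chromatic number is at most $(50+4mc_0)\ell$. The binary logarithm of the complexity is therefore at most
$$50\ell+4mc_0k^2(51+4mc_0)\ell=O(m^62^{-m})L,$$
which is at most $L$ for large $m$. In particular, the requirement $N\le\mu_j^{-A}$ in (H1) holds each time. The last gadget is the one required. ∎

### Common framework for Proposition 8

Note that (2) implies $\mu\le10^{-8x}$. We use this freely to absorb constants.

For each parity of $y$ we define a graph $O$, the *object*, containing specified induced copies of $W$, called *witnesses*. We also define at most $\mu^{-2}$ roles. For certain pairs of distinct roles, we specify *cross edges* between two copies of $O$.

Apply Lemma 2 with $\eta=\mu^2$ and place a copy of $O$ at every point. Between two points of a block, add the cross edges prescribed by their roles. Call the resulting graph $G$. Then $\chi(G)\le\mu^{-34}\chi(O)$. A clique meeting several objects lies over one block and meets at most one object of each role.

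If $x=y$, the only label is $V(G)$. In this case (G3) is symmetric in the two colours.

If $x<y$, then $x\le s$. The labels of $G$ are then the labels of all witnesses, together with the *transversals* defined below.

To verify (G3), we fix a colouring of $G(n)$ and a set $U$ of density at least $\mu$. We then use the same names for vertex sets and their blow-ups. Call a point *rich* if $U$ has density at least $\mu/2$ in its object. The rich points have density at least $\mu/2$.

When $x<y$, we are done if a witness yields its red outcome inside $U$. In that case we may therefore assume:

$(*)$ *Every subset of $U$ lying in a witness, with density at least $\mu^{3000}$ there, contains a blue $(s,n/N)$-tree.*

## 5. Proof of Proposition 8 when $y=2s$

### Construction

Put $\nu=\mu^{320}$, $\varepsilon=\nu^4$ and $M=\lceil\mu^{-79}\rceil$. Let $F$ be a prime field with $q\varepsilon^{-10}\le|F|\le2q\varepsilon^{-10}$, and take $\tau$ from Lemma 7. Fix a proper colouring $\varphi:V(W)\to\mathbb Z_q$. By (H2) and Lemma 3, there is a $\mu^2$-robust $(x',y)$-gadget $H$ of complexity at most $\mu^{-75}$.

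By (H2), choose a set $I\subseteq\{0,1\}^k$ of *addresses* and numbers $x_i\in\{1,x'\}$ with $\sum_{i\in I}x_i=x$, so that the addresses with a given first digit contribute at most $\lceil x/2\rceil\le s$. Two addresses *split at $l$* if they first differ in digit $l$. A *position* is a pair $p=(i,c)\in I\times[M]$. We regard the set of positions, the set $V(H)$ and the set of binary strings of length less than $k$ as subsets of $F$.

Let $\mathcal S_i$ be the family of labels of $H$ if $x_i>1$, and the family of singletons of $V(H)$ if $x_i=1$. Each member of $\mathcal S_i$ has clique number at most $x_i$. Fix a map $S_i:F\to\mathcal S_i$ that takes each value on at least a $\mu^{75}/2$ fraction of $F$.

**Components.** A *component* has vertices $(a,z,w)\in F^{2k}\times\mathbb Z_q^{2k}\times V(W)$. For $j\in[2k]$, put a *witness edge of type $j$* between $(a,z,w)$ and $(a,z',w')$ when
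$$ww'\in E(W)\quad\text{and}\quad z-z'=(\varphi(w)-\varphi(w'))\mathbf e_j,$$
where $\mathbf e_j$ is the $j$th unit vector. A component maps homomorphically to $W$, so its clique number is at most $s$. For each $j$, it is partitioned into the *witnesses of type $j$*, namely the sets $\{(a,z_0+\varphi(w)\mathbf e_j,w):w\in V(W)\}$.

For $\sigma\in F^{2k}$, a vertex *obeys $\sigma$ at $j$* if $z_j=\tau(a_j,\sigma_j)$. It *obeys $\sigma$* if this holds for all $j$. We shall use the following fact:
$$\text{the two ends of a type-$j$ edge cannot both obey $\sigma$ at $j$.} \tag{3}$$

**Cells.** A *cell* consists of one component for each $(v,b)\in V(H)\times F^{2k}$. For $vv'\in E(H)$, join a vertex of component $(v,b)$ to a vertex of component $(v',b')$ when both obey $(b-b')/(v-v')$.

**Objects.** Let $E=F^{2k+1}\times F^{2k+1}$, with the coordinates of each factor numbered $0,\dots,2k$. The object $O$ is a disjoint union of cells, one for each pair $(c,\xi)$, where $c\in[M]$ and $\xi=(\xi_1,\dots,\xi_k)$ is a tuple of affine maps $F\to E$. Colouring by $(v,\varphi(w))$ shows that $\chi(O)\le q\mu^{-75}$.

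**Cross edges.** The roles are the pairs $(J,i)$, where $J=\{j_1<\dots<j_k\}\subseteq[2k]$ and $i\in I$. Cross edges occur only between roles $(J,i)$ and $(J,i')$ with the same $J$ and $i\ne i'$.

Suppose that $i,i'$ split at $l$, with $i_l=0$. Take cells $(c,\xi)$ and $(c',\xi')$ in the respective objects, and put $p=(i,c)$ and $p'=(i',c')$. Compute
$$(\theta,\theta')=\xi'_l(p)-\xi_l(p'),\qquad(\lambda,\sigma)=\theta+p\theta',\qquad(\lambda',\sigma')=\theta+p'\theta', \tag{4}$$
where $\lambda,\lambda'\in F$ are the $0$th coordinates. In the first cell, take all vertices with $v\in S_i(\lambda)$ that obey $\sigma$ at every $j\ne j_l$. In the second, take all vertices with $v\in S_{i'}(\lambda')$ that obey $\sigma'$ at every $j\ne j_l$. Join these two sets completely.

### The clique number

A clique inside an object lies in one cell. If it contains a witness edge, then by (3) it lies in one component and has at most $s$ vertices. Otherwise it projects injectively onto a clique of $H$, so it has at most $y$ vertices.

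Now let $Q$ be a clique meeting several objects, and let $Q_i$ be its part at address $i$. All of $Q_i$ is adjacent to a fixed vertex in another object. Hence the $v$-coordinates of $Q_i$ lie in a single member of $\mathcal S_i$. Thus $|Q_i|\le x_i$ unless $Q_i$ contains a witness edge. If no part contains one, then $|Q|\le x\le y$.

Suppose that $Q_i$ contains a witness edge of type $j$, so $|Q_i|\le s$. By (3), every other address used by $Q$ splits from $i$ at the unique $l$ with $j_l=j$. In particular, these other addresses share their first digit.

* If none of their parts contains a witness edge, they contribute at most $s$ vertices in total.
* If $Q_{i'}$ contains a witness edge, then its type is also $j_l$. A third address would have to split at $l$ from both $i$ and $i'$, which is impossible. So $Q=Q_i\cup Q_{i'}$.

In both cases $|Q|\le2s=y$.

### Transversals

Fix $J$. A *seed* consists of $(\theta,\theta')\in E$ and multilinear polynomials $g_1,\dots,g_k$ in three variables with coefficients in $E$. Let $\psi_l$ be obtained from $(\theta,\theta')$ by setting coordinate $j_l$ of both vectors to zero. For a position $p=(i,c)$, define
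$$(\lambda^p,\sigma^p)=\theta+p\theta',\qquad
\xi^p_l(Z)=\begin{cases}g_l(p,Z,\pi)&\text{if }i_l=0,\\ g_l(Z,p,\pi)+\psi_l&\text{if }i_l=1,\end{cases}$$
where $\pi$ is the string $i_1\dots i_{l-1}$.

Let $T_p$ be the set of vertices in the cell $(c,\xi^p)$ that have $v\in S_i(\lambda^p)$ and obey $\sigma^p$. A *transversal* is specified by a block, a set $J$ and a seed. It is the union of the sets $T_{(i,c)}$, for all $i$ and $c$, taken in all objects of role $(J,i)$ over that block.

By (3), a transversal contains no witness edge. Its clique number is therefore at most $\sum x_i=x$. This proves (G1).

We have $|V(G)|\le|V(W)|(q/\mu)^{O(k^2)}$. The numbers of witnesses and of transversals are at most $(q/\mu)^{O(k^2)}$. This proves (G2).

For a uniformly random seed we need two facts.

**(F1)** For a fixed address, the triples $(\xi^p,\lambda^p,\sigma^p)$ at its $M$ positions are uniformly distributed and pairwise independent.

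**(F2)** If the addresses of $p$ and $p'$ split at $l$, then the pair in $E$ computed in (4) from $\xi^p$ and $\xi^{p'}$ is $\psi_l$. Conditional on $\xi^p$, $\xi^{p'}$ and $\psi_l$, the values $\sigma^p_{j_l}$ and $\sigma^{p'}_{j_l}$ are independent and uniform.

To prove these, take distinct positions $p,p'$ whose addresses do not split at $l'$. Either their prefixes of length $l'-1$ differ, or these prefixes and their $l'$th digits both agree. In either case, $\xi^p_{l'}$ and $\xi^{p'}_{l'}$ arise by substituting two different values for the same variable of $g_{l'}$. They are therefore independent and uniform, even given $(\theta,\theta')$. Also, $\theta+p\theta'$ and $\theta+p'\theta'$ are independent and uniform. This gives (F1).

In (F2), the terms involving $g_l$ cancel in (4), leaving $\psi_l$. The maps at level $l$ depend only on $g_l$ and $\psi_l$, and those at the other levels are independent of $(\theta,\theta')$. So $\theta_{j_l}$ and $\theta'_{j_l}$ remain independent and uniform under the conditioning. This gives (F2).

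### Verification of (G3)

**Step 1: making the witnesses blue.** Put $\beta=\mu^{1500}$. In each witness, we divide the vertices of $U$ into a red class and a blue class. We require that any subset of a class with density at least $\beta$ in the witness contains an $(s,n/N)$-tree of that colour.

If $x<y$, put everything in the blue class and use $(*)$. If $x=y$, repeatedly remove from $U$ a subset of density at least $\beta$ in the witness that contains no blue $(s,n/N)$-tree. The remainder is the blue class. The union of the at most $1/\beta$ removed sets is the red class. A subset of the red class of density at least $\beta$ meets some removed set in density at least $\beta^2=\mu^{3000}$, so it contains a red tree by (H1).

Each vertex of $U$ now has a vector of $2k$ colours, one for each type. By two applications of the pigeonhole principle, some vector occurs with density at least $2^{-2k-1}\mu\ge4\mu^2$ in each object over a set of points of density at least $4\mu^2$. This vector is constant on some $k$-set $J$. Exchanging the colours if necessary when $x=y$, we may assume that it is blue on $J$.

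By Lemma 2(b), choose such objects $O_i$, for $i\in I$, with roles $(J,i)$ in one block. Restrict $U$ to its vertices in these objects with the chosen vector. Now $U$ has density at least $4\mu^2$ in each $O_i$. Moreover, in any witness with type in $J$, every subset of $U$ of density at least $\beta$ contains a blue $(s,n/N)$-tree.

**Step 2: making the joins red.** Suppose that two completely joined witnesses with types in $J$ do not form an $(\varepsilon/2,\delta)$-red pair. Lemma 6 applies to the offending subsets, since $\mu\varepsilon/4\ge\beta$ and $4^{-5As\delta}=4^{-x/4}\ge\mu$. It gives a blue $(y,n/(2N))$-tree in $U$, and we are done. So assume that all such pairs are $(\varepsilon/2,\delta)$-red.

**Step 3: sampling.** Choose a uniform seed. Independently, choose a uniform $r^p\in F^{2k}$ for each position $p=(i,c)$. For $v\in V(H)$, let $Y_{p,v}$ be the set of vertices that obey $\sigma^p$ in component $(v,r^p+v\sigma^p)$ of cell $(c,\xi^p)$ of $O_i$. Put
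$$Y_p=\bigcup_{v\in V(H)}Y_{p,v},\qquad V_p=\bigcup_{v\in S_i(\lambda^p)}Y_{p,v}\subseteq T_p.$$
By the definition of a cell, $Y_p$ spans a blow-up $H(n')$, where $n'=|F|^{2k}|V(W)|n$.

*Claim A. With probability greater than $1/2$, all pairs $(V_p,V_{p'})$ with different addresses are $(2\nu,\delta/256)$-red.*

Fix $p,p'$ whose addresses $i,i'$ split at $l$, and fix $v,v'\in V(H)$. Condition on $\xi^p$, $\xi^{p'}$ and $\psi_l$, and on $b=r^p+v\sigma^p$ and $b'=r^{p'}+v'\sigma^{p'}$. The pair $(b,b')$ is independent of the seed. So by (F2), $\sigma^p_{j_l}$ and $\sigma^{p'}_{j_l}$ are still independent and uniform. The other coordinates of $\sigma^p$ and $\sigma^{p'}$ are determined, as are $\lambda^p$ and $\lambda^{p'}$.

Suppose that $v\in S_i(\lambda^p)$ and $v'\in S_{i'}(\lambda^{p'})$. Let $X$ be the set of vertices in the component containing $Y_{p,v}$ that obey $\sigma^p$ at all $j\ne j_l$. Define $X'$ similarly for $p',v'$. Both sets are determined by the conditioning, and by (F2) they are completely joined. Each is a disjoint union of witnesses of type $j_l$. Step 2 and Lemma 4 show that $(X,X')$ is $(\varepsilon,\delta/4)$-red.

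Using the coordinates $a_{j_l},z_{j_l}$, write $X=F\times\mathbb Z_q\times\Phi$. Then $Y_{p,v}=X_{\sigma^p_{j_l}}$, and similarly for $X'$. By Lemma 7(b), the pair $(Y_{p,v},Y_{p',v'})$ is $(\nu,\delta/64)$-red except with probability at most $20\nu$.

There are at most $\mu^{-310}$ choices of $(p,p',v,v')$, and $20\nu\mu^{-310}<1/2$. A union bound and Lemma 4 prove Claim A.

We may assume that $U$ contains no blue $(y,\mu^{75}n)$-tree, since otherwise we are done. Call $p=(i,c)$ *good* if $U\cap V_p$ contains a red $(x_i,\mu^{150}|V_p|)$-tree.

*Claim B. With probability greater than $1/2$, every address has a good position.*

Fix $i$. For each $v$, the variables $\xi^p$, $\sigma^p$ and $r^p+v\sigma^p$ are independent and uniform. Apply Lemma 7(a) successively in the $2k$ coordinates. It shows that the expected density of $U$ in $Y_p$, averaged over $c\in[M]$, is at least $4\mu^2-4k\varepsilon\ge2\mu^2$. So the expected number of $c$ for which this density is at least $\mu^2$ is at least $\mu^2M$.

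For such a $c$, some member of $\mathcal S_i$ would make $p$ good if it were selected as $S_i(\lambda^p)$. For $x_i=1$ this follows by averaging over $v$. For $x_i>1$ it follows from the robustness of $H$, because $|V_p|\le\mu^{-75}n'$.

The variable $\lambda^p$ is independent of $Y_p$, and it selects that member with probability at least $\mu^{75}/2$. Thus the expected number of good positions at $i$ is at least $M\mu^{77}/2\ge\mu^{-2}/2$. By (F1), the events that these positions are good are pairwise independent. By Chebyshev's inequality, none occurs with probability at most $2\mu^2$. Summing over at most $2^k$ addresses proves Claim B.

Fix an outcome satisfying both claims, and choose one good position for each address. Apply Lemma 5 to the corresponding sets $V_p$, with $\gamma=\mu^{150}$. Its hypothesis $2\nu\le\gamma(\delta/1024)^{2x}$ holds by (2). We obtain a red $(x,\mu^{151}n)$-tree in $U$ that lies inside one transversal. This proves (G3). ∎

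## 6. Proof of Proposition 8 when $y=s+1$

This case does not use (H2).

### Construction

Put $M=\lceil\mu^{-4}\rceil$ and $D=xM$. Let $F$ be a prime field with $\max(q,2D)<|F|\le2\max(q,2D)$. Fix a proper colouring $\varphi:V(W)\to F$.

The object $O$ has vertices $(c,e,z,w)\in[M]\times F^2\times F^2\times V(W)$. A *component* is obtained by fixing $(c,e)$. Within a component, join $(z,w)$ to $(z',w')$ when $ww'\in E(W)$ and
$$z-z'=(\varphi(w)-\varphi(w'))\,(d,2)$$
for some $d\in[D]$, called the *type* of the edge. There are no other edges in $O$.

For each $d$, a component is partitioned into the witnesses $\{(z_0+\varphi(w)(d,2),w):w\in V(W)\}$ of type $d$. The object maps homomorphically to $W$. Hence $\chi(O)\le q$, and $O$ has clique number at most $s$.

The roles are $1,\dots,x$, *apex* and *base*. In role $i\in[x]$, a vertex has *position* $p=(i-1)M+c\in[D]$. There are two kinds of cross edges.

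* For distinct roles in $[x]$, join vertices at positions $p,p'$ when
$$2(z_1-z_1')=(p-p')(z_2+z_2'). \tag{5}$$
* Join an apex vertex $(c,e,z,w)$ to a base vertex $(c',e',z',w')$ when $z_2=e_1'+ce_2'$.

### Cliques and transversals

A clique meets each object in at most one component. Every edge of $O$ changes $z_2$. So a clique that meets both an apex object and a base object has exactly one apex vertex, and at most $s+1$ vertices in all.

Next consider a clique meeting several objects with roles in $[x]$. If it contains no edge inside an object, then it has at most $x\le y$ vertices.

Otherwise it contains an edge of some type $d$ at a position $p$. For fixed $z'$, the solutions $z$ of (5) form a line with direction $(p-p',2)$. Since $|F|>2D$, every clique vertex outside this object therefore has position $p'=p-d<p$. If there were two such vertices, the same argument applied to the edge between them would give $p<p'$. So the clique has at most $s+1=y$ vertices.

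A *transversal* is specified by a block and a polynomial $g\in F[Z]$ of degree at most $2$. It consists of all vertices with $z=(g(p),g'(p))$ in the objects over that block with roles in $[x]$. Here $g'$ is the derivative. A transversal is independent inside each object, so its clique number is at most $x$. This proves (G1).

We have $|V(G)|\le|V(W)|(q/\mu)^{O(1)}$, and there are at most $(q/\mu)^{O(1)}$ witnesses and transversals. This proves (G2).

### Verification of (G3)

**Step 1: making the witnesses blue.** We show that, unless we are already done, there are objects $O_1,\dots,O_x$ with roles $1,\dots,x$ over one block such that, after shrinking $U$, property $(*)$ holds and $U$ has density at least $\mu/16$ in each $O_i$.

For $x<y$, apply Lemma 2(b) to the rich points. So let $x=y$. Call a point *red-clean* if $U$ has a subset of density at least $\mu/16$ in its object that contains no red $(s,n/N)$-tree within any component. Define *blue-clean* similarly.

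Consider a rich apex point and a rich base point in the same block. We claim that the base point is clean in some colour.

For $e'\in F^2$, let $T(e')$ be the set of vertices in the apex object with $z_2=e_1'+ce_2'$. For uniform $e'$, the density of $U$ in $T(e')$ is an average of $M$ pairwise independent $[0,1]$-valued variables, and its mean is at least $\mu/2$. By Chebyshev's inequality, it is below $\mu/4$ with probability at most $16/(M\mu^2)\le\mu/4$. Discard the base components with these values of $e'$. What remains of $U$ has density at least $\mu/4$ in the base object.

Let $\Gamma$ be a remaining component, with second index $e'$. There are at least $\mu n/4$ vertices in $U\cap T(e')$, and each is joined to at least half of $U\cap\Gamma$ in a single colour. If each of these monochromatic neighbourhoods contains an $(s,n/N)$-tree of its own colour, then $U$ contains a monochromatic $(y,\mu n/(8N))$-tree, and we are done.

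Otherwise, some subset containing at least half of $U\cap\Gamma$ has no $(s,n/N)$-tree in one of the two colours. Take such a subset in every remaining component, and keep those whose missing colour accounts for more vertices. This proves the claim.

By Lemma 2(b), the rich points that are clean in neither colour have density below $\mu^2$. Exchanging the colours if necessary, the red-clean points have density at least $(\mu/2-\mu^2)/2\ge\mu^2$. Apply Lemma 2(b) to them to choose $O_1,\dots,O_x$, and restrict $U$ to the subsets that make these points red-clean. Then (H1) gives $(*)$.

**Step 2: sampling.** Put $\rho=\mu^{3000}$. Call $u\in U$ *heavy* if its blue neighbourhood in $U$ contains a blue $(s,n/N)$-tree. If there are at least $\rho n$ heavy vertices, then $U$ contains a blue $(y,\rho n/N)$-tree, and we are done. So assume that there are fewer.

Choose $g$ uniformly among the polynomials of degree at most $2$. For $p=(i-1)M+c$, let $V_p$ be the set of vertices of $O_i$ at position $p$ with $z=(g(p),g'(p))$. For $p\ne p'$, the map
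$$g\mapsto(g(p),g'(p),g(p'),g'(p'))$$
is a bijection onto the solutions of (5). In particular, sets $V_p,V_{p'}$ in different objects are completely joined.

Let $p>p'$ belong to different objects, and choose $(u,u')\in V_p\times V_{p'}$ uniformly. Then $u'$ is uniform among the vertices at position $p'$, so it is heavy with probability below $\rho$. Given $u'$, the vertex $u$ is uniform among its neighbours at position $p$. These neighbours form a disjoint union of witnesses of type $p-p'$. If $u'\in U$ is not heavy, then by $(*)$ its blue neighbours in $U$ have density below $\rho$ in each of them.

Hence the expected proportion of pairs in $V_p\times V_{p'}$ that are blue edges inside $U$ is at most $2\rho$. There are at most $D^2\le\mu^{-10}$ choices of $p,p'$. By Markov's inequality, with probability greater than $1/2$ all these proportions are at most $\mu^8/2$. In that case all these pairs $(V_p,V_{p'})$ are $(\mu^4,1/2)$-red.

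Finally, let $h_p(g)$ be the density of $U$ in $V_p$. This function is invariant under adding multiples of $(Z-p)^2$ to $g$. Any three of the polynomials $(Z-p)^2$ span the space of polynomials of degree at most $2$. So each nontrivial additive character of that space occurs in the Fourier expansions of at most two functions $h_p$.

By Parseval's identity and the Cauchy–Schwarz inequality, the average of $h_p$ over the $M$ positions of $O_i$ has variance at most $2/M$. Its mean is at least $\mu/16$. By Chebyshev's inequality, with probability at least $1-2048x\mu^2>1/2$, every $O_i$ has a position with $h_p(g)\ge\mu/32$.

Fix $g$ with both properties, and choose one such position in each $O_i$. Apply Lemma 5 to these pairwise $(\mu^4,1/2)$-red sets, with all $x_i=1$ and $\gamma=\mu/32$. We obtain a red $(x,\mu^2n)$-tree in $U$ that lies inside one transversal. This proves (G3), and completes the proofs of Proposition 8 and Theorem 1. ∎

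## References

1. J. Balogh and W. Samotij, An efficient container lemma, *Discrete Analysis* 2020:17.
2. R. Blom, An optimal class of symmetric key generation systems, *Advances in Cryptology (EUROCRYPT 84)*, 335–338.
3. D. Conlon and A. Ferber, Lower bounds for multicolor Ramsey numbers, *Adv. Math.* 378 (2021).
4. D. Conlon, J. Fox and B. Sudakov, Recent developments in graph Ramsey theory, *Surveys in Combinatorics 2015*; arXiv:1501.02474.
5. A. Dudek and V. Rödl, On $K_s$-free subgraphs in $K_{s+k}$-free graphs and vertex Folkman numbers, *Combinatorica* 31 (2011), 39–53.
6. J. Folkman, Graphs with monochromatic complete subgraphs in every edge coloring, *SIAM J. Appl. Math.* 18 (1970), 19–24.
7. J. Fox and B. Sudakov, Dependent random choice, *Random Structures Algorithms* 38 (2011), 68–99.
8. S. Gerke, Y. Kohayakawa, V. Rödl and A. Steger, Small subsets inherit sparse $\varepsilon$-regularity, *J. Combin. Theory Ser. B* 97 (2007), 34–56.
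9. R. L. Graham, V. Rödl and A. Ruciński, On graphs with linear Ramsey numbers, *J. Graph Theory* 35 (2000), 176–192.
10. J. Nešetřil and V. Rödl, The Ramsey property for graphs with forbidden complete subgraphs, *J. Combin. Theory Ser. B* 20 (1976), 243–249.
11. V. Rödl, A. Ruciński and M. Schacht, An exponential-type upper bound for Folkman numbers, *Combinatorica* 37 (2017); arXiv:1603.00521.
12. A. Shamir, How to share a secret, *Comm. ACM* 22 (1979), 612–613.
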